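```latex
\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Lemma]{Definition}
\newtheorem{Rmk}[Lemma]{Remark}
\newtheorem{Qu}[Lemma]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\CZ}{\mu_{\mathrm{CZ}}}
\numberwithin{equation}{section}

\begin{document}
\title[The Hofer--Zehnder conjecture for symmetric closed characteristics]
{K\"unneth formula and the Hofer--Zehnder conjecture for symmetric closed characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A star-shaped hypersurface in $\R^{2n}$ with more than $n$ nondegenerate closed characteristics is expected to have infinitely many. For $n>2$ this has been proved under dynamical convexity, which restricts the index of every closed orbit. We prove it for the symmetric closed characteristics of an arbitrary centrally symmetric hypersurface, with no index condition and no hypothesis on the other orbits. We also prove a homological version, with no nondegeneracy assumption, for the non-contractible closed orbits of every Reeb flow on the standard $\R\PP^{2n-1}$. The proofs combine a K\"unneth formula with a Smith inequality which involves both homotopy classes of loops.
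\end{abstract}
\maketitle

\section{Introduction}

Kang \cite{Ka} showed that the Rabinowitz action functional of a product splits, and used the resulting K\"unneth formula to find infinitely many leafwise intersection points. That method needs a large homology. For closed characteristics of a star-shaped hypersurface in $\R^{2n}$ the homology is small: the iterates of the $n$ closed characteristics of an irrational ellipsoid already account for all of it. The Reeb version of the Hofer--Zehnder conjecture (\cite{HZ}, see also \cite{CGG1,CGG3}) predicts that one nondegenerate closed characteristic beyond these $n$ forces infinitely many. In this article we apply a K\"unneth formula to the product of a flow with itself, and obtain results of this kind without any convexity assumption.

Let $\Sigma\subset\R^{2n}$ be a smooth compact hypersurface, star-shaped with respect to the origin, such that $\Sigma=-\Sigma$. Let $H$ be the positively $2$-homogeneous function with $H^{-1}(1)=\Sigma$, and let $\phi^t$ be its Hamiltonian flow. On $\Sigma$ this is the Reeb flow, and every Reeb flow on the standard contact $\R\PP^{2n-1}$ arises as $\Sigma/{\pm1}$.

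\begin{Def}
A \emph{closed characteristic} is a simple closed orbit $x\subset\Sigma$. We write $T_x$ for its period. It is \emph{nondegenerate} if no eigenvalue of its linearized return map is a root of unity, and \emph{symmetric} if $x=-x$.
\end{Def}

Symmetric closed characteristics correspond to the non-contractible simple closed orbits on $\R\PP^{2n-1}$.

\medskip
\noindent\textbf{Theorem A.}
\emph{Suppose that $\Sigma$ carries $n+1$ nondegenerate closed characteristics, at least $n$ of which are symmetric. Then $\Sigma$ carries infinitely many closed characteristics.}

\begin{Rmk}
The number $n+1$ is sharp, since an irrational ellipsoid has exactly $n$ closed characteristics, all nondegenerate and symmetric. The other closed characteristics of $\Sigma$ may be degenerate and may have any index.
\end{Rmk}

\begin{Def}
A \emph{twisted orbit} is a pair $(x,t)$, where $x$ is a closed characteristic, $t>0$, and $\phi^t=-\id$ on $x$. Equivalently, $x$ is symmetric and $t$ is an odd multiple of $T_x/2$.
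\end{Def}

Twisted orbits are the non-contractible closed orbits on $\R\PP^{2n-1}$, simple or not. Each has a graded local cohomology $C^*(x,t)$ with $\Z/2$-coefficients, defined in Section 2. We call the orbit \emph{visible} if $C^*(x,t)\neq0$. In the nondegenerate case $C^*(x,t)$ is a shifted copy of $\HH^*(S^1)$. The next theorem says that a flow with finitely many closed characteristics has no homologically unnecessary twisted orbit.

\medskip
\noindent\textbf{Theorem B.}
\emph{Suppose that $\Sigma$ carries finitely many closed characteristics, possibly degenerate. Then}
\begin{enumerate}
\item[(B1)] \emph{the sum over all twisted orbits satisfies}
\[
\bigoplus_{(x,t)}C^k(x,t)\cong
\begin{cases}\Z/2,&k\geq0,\\ 0,&k<0;\end{cases}
\]
\item[(B2)] \emph{the degree increases strictly with the period $t$, and the twisted orbits of any one period contribute at most two dimensions in total.}
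\end{enumerate}

In Section 5 we derive two corollaries.

\medskip
\noindent\textbf{Corollary A.}
\emph{If all closed characteristics on $\Sigma$ are nondegenerate and symmetric, then there are exactly $n$ of them or infinitely many.}

\medskip
\noindent\textbf{Corollary B.}
\emph{Let $\Delta_x$ be the mean index of $x$. Each of the following conditions implies that $\Sigma$ carries infinitely many closed characteristics.}
\begin{enumerate}
\item \emph{There is a visible twisted orbit $(x,t)$ with $\Delta_x\leq0$.}
\item \emph{There are visible twisted orbits $(x,t)$, $(x',t')$ with $\Delta_x/T_x\neq\Delta_{x'}/T_{x'}$.}
\item \emph{Two distinct nondegenerate twisted orbits have the same period or the same index.}
\end{enumerate}

\begin{Rmk}
These results fall short of the full conjecture. We use the central symmetry throughout. Even with it, we do not exclude a flow with finitely many closed characteristics of which fewer than $n$ are symmetric, the others occurring in pairs $x,-x$.
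\end{Rmk}

\begin{Qu}
If $\Sigma$ carries finitely many closed characteristics, is every nondegenerate one symmetric?
\end{Qu}

\subsection{Closed characteristics and leafwise intersections}

The points of symmetric closed characteristics are the leafwise intersection points of the Hamiltonian diffeomorphism $-\id$. The period $t$ of a twisted orbit plays the role of the Lagrange multiplier in \cite{AF1,Ka}. We work with a finite dimensional action functional, in the manner of Chaperon \cite{Cha} and Givental \cite{Gi}. Its Rabinowitz Floer counterpart is studied in \cite{AF2}, but we need no Floer theory.

For $n=2$ every star-shaped hypersurface has two or infinitely many closed characteristics \cite{CHHL}. In higher dimensions, Liu--Long--Zhu \cite{LLZ} found $n$ closed characteristics on symmetric convex hypersurfaces. \c{C}ineli--Ginzburg--G\"urel proved the Hofer--Zehnder conjecture for nondegenerate dynamically convex flows, first under central symmetry \cite{CGG1} and then, for non-alternating orbits, without it \cite{CGG3}. Without dynamical convexity they showed that filtered symplectic homology is bounded when there are finitely many closed characteristics, and that an orbit of negative mean index in a nondegenerate flow forces infinitely many \cite{CGG2}.

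Our strategy is modelled on Shelukhin's proof of the Hofer--Zehnder conjecture for Hamiltonian diffeomorphisms \cite{Sh}, and on its generating function version by Allais \cite{Al}. There a product structure bounds the unnecessary homology, while a Smith inequality makes it grow. For Reeb flows, Smith inequalities are used in \cite{CGG1} as monotonicity statements. The additional point here is that the half rotation of contractible loops in $\R\PP^{2n-1}$ fixes the double covers of loops from \emph{both} homotopy classes. Hence unnecessary twisted homology adds to the untwisted one whenever the period is doubled. The index $\iota$ below and its quasi-additivity are due to Givental \cite{Gi}, and Lemma \ref{lem:GM} is the argument of Gromoll--Meyer \cite{GM}.

\section{The discrete action functional}

\emph{From now on $\Sigma$ has finitely many closed characteristics.} All cohomology has $\Z/2$-coefficients. The group $G=\{\pm1\}$ acts on every vector space by scalar multiplication, and $\Lambda=\HH^*_G(\mathrm{pt})=(\Z/2)[a]$ with $\deg a=1$.

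\subsection{Index and torsion}

Let $F$ be an even $2$-homogeneous $C^1$ function on a finite dimensional vector space $V$. Let $Y(F)\subset\PP(V)$ be the projectivization of $\{F<0\}$, and put
\[
K(F):=\HH^*_G\big(V,\{F<0\}\big).
\]
This is equivariant cohomology with supports in $\{F\geq0\}$. Consider the exact sequence
\[
\cdots\longrightarrow K(F)\longrightarrow\Lambda\longrightarrow\HH^*(Y(F))\longrightarrow\cdots.
\]
The image of $K(F)$ in $\Lambda$ is an ideal $(a^{\iota(F)})$, where $\iota(F)$ is the rank of $\HH^*(\PP(V))\to\HH^*(Y(F))$. The kernel of $K(F)\to\Lambda$ is the torsion submodule of $K(F)$. We denote its dimension by $\ell(F)$. For a quadratic form, $\iota$ is the Morse index and $\ell=0$.

We call $F$ \emph{regular} if $0$ is its only critical point. By Euler's identity, $\overline{Y(F)}$ is then a compact $C^1$ submanifold with boundary of $\PP(V)$, and
\begin{equation}\label{eq:betti}
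\dim\HH^*\big(\overline{Y(F)}\big)=\iota(F)+\ell(F),\qquad
\dim\HH^*\big(\PP(V),\overline{Y(F)}\big)=\dim V-\iota(F)+\ell(F).
\end{equation}
Along a $C^1$-continuous family of regular functions these manifolds move by isotopy, and this identifies the modules $K(F)$.

\subsection{Broken orbits}

Write points of $\R^{2n}$ as $(q,p)$. Since $\nabla H$ is Lipschitz, there is $s_0>0$ such that for $|s|\leq s_0$ the map $\phi^s(q,p)=(Q,P)$ has a generating function $S_s$:
\[
Q=q+\partial_PS_s(q,P),\qquad p=P+\partial_qS_s(q,P).
\]
The function $S_s$ is even, $2$-homogeneous, $C^1$, and smooth away from the origin, and $S_0=0$. The Hamilton--Jacobi equation $\partial_sS_s(q,P)=H(Q,P)$ gives constants $0<c_1\leq c_2$ with
\begin{equation}\label{eq:HJ}
c_1|w|^2\leq\partial_sS_s(w)\leq c_2|w|^2.
\end{equation}
For a tuple $\s=(s_1,\dots,s_m)\in[-s_0,s_0]^m$ we define two functions on $V_m=(\R^{2n})^m$:
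\[
\Phi^\pm_\s=\sum_{j=1}^m\Big(p_j\cdot(q_{j+1}-q_j)-S_{s_j}(q_j,p_j)\Big),\qquad q_{m+1}:=\pm q_1.
\]
Put $p_0=\pm p_m$ and $z_j=(q_j,p_{j-1})$. The critical point equations read $z_{j+1}=\phi^{s_j}(z_j)$. So critical points correspond to solutions of $\phi^t(z)=\pm z$, where $t=\sum s_j$ is the \emph{time} of $\s$. We call $t\in\R$ \emph{$\pm$regular} if $z=0$ is the only solution. The other values of $t$ form a discrete set. When no sign is indicated we mean $+$.

\begin{Lemma}\label{lem:stab}
Appending a zero to $\s$ induces an isomorphism $K(\Phi^\pm_\s)\to K(\Phi^\pm_{(\s,0)})$ of degree $n$.
\end{Lemma}

\begin{proof}
In the coordinates $u=q_{m+1}\mp q_1$ and $w=p_m-p_{m+1}$ we have $\Phi^\pm_{(\s,0)}=\Phi^\pm_\s+u\cdot w$. Pull back to $\{u=0\}$ and apply the Thom isomorphism. This identifies $K(\Phi^\pm_\s)$ with the cohomology of $V_{m+1}$ relative to $\{\Phi^\pm_\s<0\}\cup\{u\neq0\}$. That set contains $\{\Phi^\pm_\s+u\cdot w<0\}$. Forgetting $w$ maps both of these open sets onto the same set with convex fibres, so the inclusion is a homotopy equivalence.
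\end{proof}

We write $K^\pm(\s)$ for $K(\Phi^\pm_\s)$ with degrees lowered by $nm$. Tuples of given length and time form a convex set. Hence, for $\pm$regular $t$, we obtain
\[
K^\pm(t):=K^\pm(\s),\qquad\iota^\pm(t):=\iota(\Phi^\pm_\s)-nm,\qquad\ell^\pm(t):=\ell(\Phi^\pm_\s).
\]
These are independent of $\s$ and locally constant in $t$.

If $\s\geq\s'$ in each entry, then $\Phi^\pm_\s\leq\Phi^\pm_{\s'}$ by \eqref{eq:HJ}. So there is a \emph{continuation map} $K^\pm(\s)\to K^\pm(\s')$, which commutes with the maps to $\Lambda$ and with Lemma \ref{lem:stab}. Pairs $\s\geq\s'$ with given times again form a convex set. Thus we get maps $K^\pm(t)\to K^\pm(t')$ for $\pm$regular $t\geq t'$, and $\iota^\pm$ is non-decreasing.

For $m=1$ we have $\Phi^+_s=-S_s$ and $\Phi^-_0=-2p\cdot q$. Therefore
\begin{equation}\label{eq:small}
\iota^+(\pm s)=\pm n,\quad\ell^+(\pm s)=0\quad(0<s\leq s_0),\qquad\iota^-(0)=\ell^-(0)=0.
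\end{equation}

\begin{Lemma}\label{lem:sandwich}
Let $-C$ and $-C'$ be regular, with $C>0$ and $c_1C'\geq c_2C$. Then
\[
\iota^+(-C)\leq-n\big(2\lfloor c_1C/\pi\rfloor+1\big),
\]
and $K^+(-C)\to K^+(-C')$ vanishes on torsion.
\end{Lemma}

\begin{proof}
Use $m$ equal steps, with $m$ large. Let $B=\sum p_j\cdot(q_{j+1}-q_j)$ and $B_c=B+\frac cm|\cdot|^2$. By \eqref{eq:HJ},
\[
B_{c_1C}\leq\Phi^+_{-C}\leq B_{c_2C}\leq\Phi^+_{-C'}.
\]
So the continuation map factors through the torsion-free module $K(B_{c_2C})$. The eigenvalues of $B$ are $\pm|\sin(\pi\nu/m)|$ for $\nu\in\Z/m$, each repeated $n$ times. Hence the Morse index of $B_c$ is at most $nm-n(2\lfloor c/\pi\rfloor+1)$.
\end{proof}

\subsection{Local cohomology}

Take $m$ equal steps $t/m$. By \eqref{eq:HJ}, $\partial_t\Phi^\pm_t<0$ away from the origin. So the equation $\Phi^\pm_t=0$ defines a $C^1$ function $t=\TT$ on an open subset of $\PP(V_m)$, and the sets $Y^\pm_t:=Y(\Phi^\pm_t)$ grow as the sublevel sets of $\TT$ do.

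The critical set of $\TT$ at a level $t>0$ is a finite union of circles. There is one circle $Z$ for each set $x\cup(-x)$ on which $\phi^t=\pm\id$, and $\TT$ is smooth near it. We define
\[
C^*(x,t):=\HH^{*+nm}\big(Y^\pm_t\cup Z,\,Y^\pm_t\big).
\]
We use the following standard properties of critical groups, see \cite{Chg,GM}. They are finite dimensional. They are invariant under deformations which keep the critical set uniformly isolated. Adding a nondegenerate quadratic form on a vector bundle shifts them by its index. In particular $C^*(x,t)$ does not depend on $m$: append zeros as in Lemma \ref{lem:stab}, and then deform the proportions of the steps. Finally, for small $\epsilon>0$,
\begin{equation}\label{eq:morse}
\HH^{*+nm}\big(Y^\pm_{t+\epsilon},Y^\pm_{t-\epsilon}\big)\cong\bigoplus_ZC^*(x,t).
\end{equation}
If the orbit is nondegenerate, then $Z$ is a Morse--Bott circle and $\dim C^*(x,t)=2$. We call the lower of its two degrees the \emph{index} of $(x,t)$.

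\begin{Lemma}\label{lem:jump}
Let $i=\iota^\pm(t-\epsilon)$ and $i'=\iota^\pm(t+\epsilon)$.
\begin{enumerate}
\item The jump $i'-i$ is at most $2$, and at most the dimension of \eqref{eq:morse}.
\item If $\ell^\pm(t-\epsilon)=\ell^\pm(t+\epsilon)=0$, then \eqref{eq:morse} has dimension one in each of the degrees $i,\dots,i'-1$ and vanishes in all other degrees.
\end{enumerate}
\end{Lemma}

\begin{proof}
Statement (2) and the second bound in (1) follow from the exact sequence of the pair. For the first bound, deform $Y^\pm_{t+\epsilon}$ into $Y^\pm_{t-\epsilon}\cup U$, where $U$ is a tubular neighborhood of the critical circles. The class $a^{i+nm}$ vanishes on $Y^\pm_{t-\epsilon}$, and $a^2$ vanishes on $U$. So their product vanishes on $Y^\pm_{t+\epsilon}$.
\end{proof}

\begin{Lemma}\label{lem:GM}
For every closed characteristic $x$ there is an integer $M\geq1$ such that $\dim C^*(x,kT_x)$ depends only on $\gcd(k,M)$. If $x$ is symmetric, the same holds for $\dim C^*(x,kT_x/2)$ with $k$ odd.
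\end{Lemma}

\begin{proof}
In the first case put $\tau=T_x$ and use the sign $+$. In the second put $\tau=T_x/2$ and use $-$. Let $A=\pm d\phi^\tau(z)$ for a point $z\in x$. Let $M$ be a common multiple of the orders of those eigenvalues of $A$ which are roots of unity. For $d=\gcd(k,M)$ we then have $\ker(A^k-1)=\ker(A^d-1)$.

Describe the time $k\tau$ with $km$ equal steps, and regard $V_{km}$ as the space of sequences with $w_{j+km}=\pm w_j$. The orthogonal map $(w_j)\mapsto(\pm w_{j+dm})$ has finite order and preserves every $\Phi^\pm_t$. Its fixed subspace $V'$ is a copy of $V_{dm}$, and $Z\subset\PP(V')$. On $\PP(V')$ the function $\TT$ is $k/d$ times the corresponding function for $(x,d\tau)$.

By symmetry, the normal derivative of $\TT$ vanishes along $\PP(V')$. At a point over $Z$, the kernel of the Hessian of $\Phi^\pm_{k\tau}$ is $\ker(A^k-1)$, so it lies in $V'$. Hence the normal Hessian is nondegenerate near $Z$. The Morse lemma with parameters and the Thom isomorphism show that $C^*(x,k\tau)$ is a shift of $C^*(x,d\tau)$.
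\end{proof}

\section{K\"unneth formula}

In this section we bound $\ell^+$. Let $(F\oplus F')(v,v')=F(v)+F'(v')$. Since
\[
\{F\geq0\}\times\{F'\geq0\}\subset\{F\oplus F'\geq0\},
\]
the cross product gives a map $K(F)\otimes K(F')\to K(F\oplus F')$. It covers the multiplication of $\Lambda$.

\begin{Lemma}\label{lem:kunneth}
If $F$ and $F'$ are regular, then $\iota(F\oplus F')=\iota(F)+\iota(F')$. In other words, the cross product is an isomorphism modulo torsion.
\end{Lemma}

\begin{proof}
The cross product gives the inequality $\leq$. Lefschetz duality in $\PP(V)$ gives $\iota(F)+\iota(-F)=\dim V$ for every regular $F$. So the same inequality for $-F$ and $-F'$ is the reverse inequality for $F$ and $F'$.
\end{proof}

Next suppose that two functions $F_0,F_1$ on $V$ agree on a linear subspace $W$ of codimension $n$. Restriction to $W$, followed by the Gysin map of $W\subset V$, is a homomorphism
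\begin{equation}\label{eq:gysin}
K(F_0)\longrightarrow K(F_0|_W)=K(F_1|_W)\longrightarrow K(F_1)
\end{equation}
which covers multiplication by $a^n$ on $\Lambda$. By symmetry,
\begin{equation}\label{eq:codim}
|\iota(F_0)-\iota(F_1)|\leq n.
\end{equation}

Let $\s\s'$ be the concatenation of two tuples of lengths $m$ and $m'$. Then
\[
\Phi^+_{\s\s'}=\Phi^+_\s\oplus\Phi^+_{\s'}+(p_m-p'_{m'})\cdot(q'_1-q_1).
\]
So $\Phi^+_{\s\s'}$ agrees with the split function on $W=\{q_1=q_1'\}$.

\begin{Lemma}\label{lem:quasi}
If $t$, $t'$ and $t+t'$ are regular, then
\begin{equation}\label{eq:quasi}
|\iota^+(t+t')-\iota^+(t)-\iota^+(t')|\leq n.
\end{equation}
Moreover, for regular values,
\begin{enumerate}
\item $\iota^+(-t)=-\iota^+(t)$;
\item $\iota^+(t)-\iota^+(t')\leq2n$ if $0<t-t'\leq s_0$;
\item $|\iota^+(t)-\sigma t|\leq n$ for a constant $\sigma>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Inequality \eqref{eq:quasi} follows from Lemma \ref{lem:kunneth} and \eqref{eq:codim}. Apply it to $t$ and $-t\pm\epsilon$, with $\epsilon$ small. By \eqref{eq:small}, the number $\iota^+(t)+\iota^+(-t)$ is within $n$ of both $n$ and $-n$. This proves (1). Statement (2) is immediate from \eqref{eq:quasi} and \eqref{eq:small}.

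If all positive multiples of $t>0$ are regular, then \eqref{eq:quasi} shows that $\iota^+(kt)/k$ converges to a limit within $n$ of $\iota^+(t)$. Since $\iota^+$ is monotone, this limit is $\sigma t$ with $\sigma$ independent of $t$. Such $t$ are dense, so the estimate in (3) follows. Lemma \ref{lem:sandwich} gives $\sigma>0$.
\end{proof}

For arbitrary tuples, the cross product followed by \eqref{eq:gysin} defines a $\Lambda$-bilinear product
\[
K^+(\s)\times K^+(\s')\longrightarrow K^+(\s\s'),\qquad\deg(\alpha\beta)=\deg\alpha+\deg\beta+n.
\]
It has the following properties.
\begin{enumerate}
\item[(P1)] The product of two non-torsion classes is non-torsion. This is seen in $\Lambda$.
\item[(P2)] The product is associative. Indeed, Gysin maps commute with restriction to transverse subspaces. So both triple products are the cross product, restricted to $\{q_1=q'_1=q''_1\}$ and pushed forward.
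\item[(P3)] It commutes with continuation maps, since these only enlarge supports. It also commutes with the identifications given by a deformation of $\s'$ with fixed time, provided that the times of $\s'$ and $\s\s'$ are regular. To see this, perform the construction over the interval of deformation and restrict to its ends.
\item[(P4)] We have $\Phi^+_{(0)}=0$, so $K^+((0))$ is free on a class $1$ of degree $-n$. The map $\alpha\mapsto\alpha\cdot1$ is the isomorphism of Lemma \ref{lem:stab}, by the construction of the latter.
\end{enumerate}

\begin{Lemma}\label{lem:factor}
Let $t'+t''=-C<0$ and $C'\geq C$. Assume that $t$, $t'$, $t''$, $-C$, $-C'$, $t-C$ and $t-C'$ are regular, and that
\begin{enumerate}
\item $0<t+t'\leq s_0$,
\item $\iota^+(t')+\iota^+(t'')\leq-2n$,
\item $K^+(-C)\to K^+(-C')$ vanishes on torsion.
\end{enumerate}
Then $K^+(t)\to K^+(t-C')$ vanishes on torsion.
\end{Lemma}

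\begin{proof}
Choose long tuples $\s,\s',\s''$ with times $t,t',t''$. Let $\mathbf 0\geq\mathbf e\geq\mathbf e'$ be the tuples with equal steps, of the same length as $\s'\s''$, with times $0,-C,-C'$. Let $e\in K^+(\mathbf e)$ and $e'\in K^+(\mathbf e')$ be the images of $1\cdots1\in K^+(\mathbf 0)$. These classes are non-torsion of degree $-n$. By (P2)--(P4), the continuation map in question is $\alpha\mapsto\alpha e'$.

By (2), after multiplying by a power of $a$ we find non-torsion classes $\beta\in K^+(\s')$ and $\gamma\in K^+(\s'')$ whose degrees add up to $-2n$. Deform $\s'\s''$ to $\mathbf e$, and let $\eta\in K^+(\mathbf e)$ correspond to $\beta\gamma$. By (P1), $\eta$ is non-torsion of degree $-n$. Thus $\eta$ and $e$ have the same image in $\Lambda$, and $\eta-e$ is torsion. By (3), the image of $\eta$ in $K^+(\mathbf e')$ is $e'$.

Let $\alpha\in K^+(\s)$ be torsion. By (1) and \eqref{eq:small}, the module $K^+(\s\s')$ is torsion-free, so $\alpha\beta=0$. Then $\alpha(\beta\gamma)=0$ by (P2). Now (P3) gives $\alpha\eta=0$, and hence $\alpha e'=0$.
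\end{proof}

\begin{Prop}\label{prop:bounded}
There is $C_*>0$ such that $K^+(t)\to K^+(t_0)$ vanishes on torsion for all regular $t,t_0$ with $t-t_0\geq C_*$. Consequently $\ell^+$ is bounded on the positive regular values.
\end{Prop}

\begin{proof}
Put $C_0=\pi/c_1+1$ and $C_*=c_2C_0/c_1+1$. Given a regular $t$, choose
\[
s\in(0,s_0),\qquad C\in(C_0-1,C_0),\qquad C'\in(C_*-1,C_*),
\]
and set $t'=s-t$ and $t''=t-s-C$. For generic choices all the values in Lemma \ref{lem:factor} are regular. Lemma \ref{lem:s```
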